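# Golod's theorem with finitely many relations, and nil algebras of polynomial growth over every field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every field we construct a finitely presented infinite-dimensional nil algebra of finite Gelfand–Kirillov dimension. For every $r$ we also construct a finitely presented infinite-dimensional algebra whose $r$-generated subalgebras are nilpotent, and for every prime $p$ a finitely presented infinite $p$-group whose $r$-generated subgroups are finite. The same construction gives finitely presented infinite-dimensional nil Lie algebras, and a finitely presented infinite semigroup satisfying $x^2=0$.

## 1. Introduction

### Previous results

For every field and every $r$, Golod [Go] constructed an infinite-dimensional finitely generated algebra whose $r$-generated subalgebras are nilpotent. He deduced that there are infinite finitely generated $p$-groups whose $r$-generated subgroups are finite. His construction uses infinitely many relations, and his algebras grow exponentially. Much later work has tried to remove these two features.

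*Finite presentation.* Ol'shanskii and Sapir [OS] constructed finitely presented non-amenable torsion-by-cyclic groups. Ivanov-Pogodaev and Kanel-Belov [IK] solved the Shevrin–Sapir problem by constructing an infinite finitely presented semigroup with $x^9=0$. Their motivating problems were Latyshev's question on finitely presented nil rings and the Burnside problem for finitely presented groups. For squares, [IM] gives a finitely presented semigroup with an infinite square-free ideal.

I also recall two 2026 OpenAI manuscripts [OA] announcing a finitely presented infinite-dimensional nil algebra over $\mathbb F_2$ and an infinite finitely presented residually finite $2$-group. I have not been able to consult them. I treat those statements as known, and no proof below depends on them.

*Growth.* Over countable fields, Lenagan and Smoktunowicz [LS] constructed finitely generated infinite-dimensional nil algebras of finite Gelfand–Kirillov (GK) dimension, and [LSY] lowered the bound to $3$. Over arbitrary fields, Bell and Young [BY] obtained subexponential growth. Bell, Small and Smoktunowicz [BSS, Questions 4 and 5] ask whether an infinite-dimensional finitely generated algebraic algebra of finite GK dimension can be finitely presented, and whether one exists over an uncountable field.

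### New results

Rings are associative and need not have a unit. Call a ring *binomial* if it is defined by finitely many generators and finitely many relations $xy=0$ or $xy=\pm x'y'$ between generators. For a commutative unital ring $K$, put $A^K=A\otimes_{\mathbb Z}K$.

**Theorem A.** There is a binomial ring $A$ such that, for every field $K$, the algebra $A^K$ is infinite-dimensional, has finite GK dimension, and all the matrix algebras $M_d(A^K)$ are nil.

This answers Latyshev's question over every field, and both questions of [BSS]. To my knowledge, over uncountable fields not even a finitely generated example was known.

**Theorem B.** For every $r$ there is a binomial ring $A$ such that, for every field $K$, the algebra $A^K$ has exponential growth and every $r$-generated subalgebra of every $M_d(A^K)$ is nilpotent.

**Theorem C.** For every prime $p$ and every $r\ge1$ there is an infinite finitely presented group with Kazhdan's property (T) in which every $r$-generated subgroup is a finite $p$-group. In particular, a finitely presented Engel group need not be nilpotent.

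**Theorem D.** Over every field there is a finitely presented infinite-dimensional Lie algebra of polynomial growth in which every element is ad-nilpotent. For every $r$ there is also a finitely presented infinite-dimensional Lie algebra whose $r$-generated subalgebras are nilpotent.

**Theorem E.** There is an infinite finitely presented semigroup of polynomial growth satisfying the identity $x^2=0$.

The exponent in Theorem E is optimal. The Burnside problem for finitely presented groups of *bounded* exponent is not settled here.

### Method

We build binomial rings $A_k$, each of which simulates $A_{k+1}$. Self-simulation comes from Gács [Ga] and Durand–Romashchenko–Shen [DRS]. As I recall it, [OA] also uses self-simulation to make matrices of linear forms nilpotent, and then passes to a Steinberg group. I credit that general plan to [OA].

Our mechanism is as follows. A generator consists of *control* and *data*. The relations never read the data, and can only overwrite one bit of it. Hence any computation, even a corrupted one, damages at most one bit of a simulated letter. By equating two different sequences of overwrites, we force certain data to behave like a determinant. Determinants vanish on data from a small subspace, even after a little damage. Products of a few matrices produce only such data.

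Logarithms are to base $2$.

## 2. The presentations

### 2.1. Parameters and rules

Put $B=2^{16}$, and for $k\ge1$ put
$$n_k=B^k,\qquad L_k=2^{n_k},\qquad s_k=20n_k,\qquad f_1=B^2,\qquad f_{k+1}=\ell_kf_k .$$
There are two variants, which we treat together:

- the **sparse** variant, with $\ell_k=B$;
- the **dense** variant, with $\ell_k=L_k-1$.

The set of *controls* and the alphabet at level $k$ are
$$C_k=\mathbb Z/8\times\{0,1\}^{s_k},\qquad \Sigma_k=C_k\times\{0,1\}^{f_k}.$$
The two coordinates of a control are its *colour* and its *code*. The second coordinate of a letter is its *data*. In both variants,
$$\ell_k\ge B,\qquad Bn_k\le f_k\le L_k,\qquad \log|C_k|\le f_k/100. \tag{1}$$

We write $[\mathbf c;z]$ for the word with control word $\mathbf c$ and concatenated data $z$.

A *write* is a map on bit strings that either does nothing or sets one specified bit to a specified value. A *rule* assigns to each $(x,y)\in C_k^2$ a tuple $(\varepsilon,x',y',\omega)$, where $\varepsilon\in\{0,\pm1\}$, $x',y'\in C_k$ and $\omega$ is a write. It stands for the relations
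$$[xy;z]=\varepsilon\,[x'y';\omega z]\qquad\text{for all }z\in\{0,1\}^{2f_k}.$$

An integer $\mu=6j+3a+\varepsilon+1$, with $j\ge0$, $a\in\{0,1\}$ and $\varepsilon\in\{0,\pm1\}$, *encodes* the coefficient $\varepsilon$ and the write "set bit $j$ to $a$". Bits are numbered from $1$, and the write does nothing if there is no bit $j$.

### 2.2. Determinants and jobs

Call $k$ *special* if $k=j+f_j/16$ for some $j$. This $j$ is unique. Put $b=f_j$ and $m=2^b$. Then $f_k/b$ is an integer and $f_k/b\ge B^{k-j}=m$.

Cut a string $z\in\{0,1\}^{f_k}$ into *rows* of $b$ bits, and call the first $m$ rows *active*. If the active rows are distinct, they form a permutation of the lexicographically ordered set $\{0,1\}^b$, and we let $\chi(z)$ be its sign. Otherwise put $\chi(z)=0$.

If $k$ is not special, there are no active rows and $\chi=1$. In either case let $z^\circ$ be the string whose active rows are in strictly increasing order and whose other bits are $0$. Thus $\chi(z^\circ)=1$.

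We name certain lists of writes, each ordered from left to right:

- $\langle *\rangle$ sets every bit outside the active rows to $0$;
- for special $k$, $1\le i<m$ and $u,v\in\{0,1\}^b$, the list $\langle i,u,v\rangle$ writes $u$ in row $i$ and $v$ in row $i+1$.

A *job* $\nu$ is either $\varnothing$, or a name together with a counter $e$ between $0$ and the length of the named list. It is *fresh* if $e=0$. We write $\nu z$ for the result of applying to $z$ all the writes of the list after the first $e$, and put $\varnothing z=z$. Since $b\le16k$, a job can be stored in $2n_k$ bits.

### 2.3. Machines

A *machine* of size $h\ge8$ is a map $\pi$ from $\{0,\dots,h-1\}^2$ to itself, acting on pairs (state, symbol). We extend it by the identity to all other pairs of nonnegative integers. It runs on a finite tape by making complete passes, alternately rightwards and leftwards, beginning rightwards, and applying $\pi$ at each tape cell.

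For $h\le k$ and $\kappa\in\mathbb Z/8$, the *header* $\theta(\pi,k,\kappa)\in\{0,1,2,3\}^{2s_k}$ lists $k$, $\kappa$, $h$ and the table of $\pi$ in binary. The symbol $2$ is used for separation and padding, and the last symbol is $3$.

We now fix $\pi$ and $k\ge h$, and define a system $\mathcal R(\pi,k)$ of six rules. Write $L=L_k$, $\ell=\ell_k$ and $s=s_{k+1}$.

### 2.4. Cells and legal words

A *cell* is a record with four fields.

1. An **address** $\kappa L+o\in\mathbb Z/8L$, with *offset* $0\le o<L$ and *parent colour* $\kappa\in\mathbb Z/8$. The cell is *public* if $o<\ell$, and *private* otherwise. It is a *tape cell* if $1\le o\le s$.

2. A **status**, which is idle, $\triangleright$, $\triangleleft$, or a *head* $H(t,\mu)$ with $0\le t\le L+2$ and $0\le\mu<L^3$. A non-idle cell also has a *position* $0\le\rho<2L$, with $\rho\equiv o\pmod L$. A head faces right if $t$ is odd and left if $t$ is even. It is *releasing* if $t=L+2$. We require $\rho<2L-1$ for $\triangleright$ and for right-facing heads, and $\rho>0$ for $\triangleleft$ and for left-facing heads.

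3. A **symbol** $0\le\gamma<h$. It is $0$ outside tape cells, and is at most $1$ in idle cells.

4. A **job**, which is $\varnothing$ in public cells.

Written in fixed-width binary fields, a cell takes fewer than $s_k$ bits. We identify it with the control whose code is this string padded by zeros, and whose colour is the address modulo $8$.

A cell is *linked left* if it is non-idle and $\rho>0$. It is *linked right* if it is non-idle, is not a releasing head, and $\rho<2L-1$. A pair $xy$ of controls is *legal* if:

- $x$ and $y$ are cells, and the address of $y$ is that of $x$ plus $1$;
- $x$ is linked right if and only if $y$ is linked left;
- when they are so linked, $\rho(y)=\rho(x)+1$ and their statuses are $\triangleright\triangleright$, $\triangleright H$, $H\triangleleft$ or $\triangleleft\triangleleft$.

A word is *legal* if all its adjacent pairs of controls are legal.

Informally, a block of $L$ cells stores one letter of the next level. A head works in a window of two blocks, with positions $0,\dots,2L-1$, and the arrows point towards it. The window has $2s$ tape cells and $2\ell f_k=2f_{k+1}$ bits of public data. We number both from left to right.

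### 2.5. The six rules

Anything not mentioned is left unchanged. The default coefficient is $1$, and the default write does nothing. On an illegal pair every rule has coefficient $0$. On a legal pair $xy$ the rules are as follows.

**Rule 0 (Step).** Suppose that one of $x,y$ is a head $H(t,\mu)$ facing the other. The head first acts on its own cell.

- *Load*, $t=0$. In tape cell number $i$, replace $\gamma$ by $(\gamma\bmod2)+2\theta_i$, where $\theta=\theta(\pi,k+1,\kappa-\lfloor\rho/L\rfloor)$.
- *Compute*, $1\le t\le L-1$. In a tape cell, replace $(\mu,\gamma)$ by $\pi(\mu,\gamma)$.
- *Read*, $t=L$. In a tape cell, replace $\mu$ by $2\mu+(\lfloor\gamma/2\rfloor\bmod2)$, reduced modulo $L^3$.
- *Execute*, $t=L+1$. The integer $\mu$ encodes a coefficient and a write on the public data of the window. If $\rho=0$, that coefficient is the coefficient of the rule. If the bit to be written lies in this cell, perform the write.
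- *Release*, $t=L+2$. Replace $\gamma$ by $\gamma\bmod2$.

The head then moves to the other cell. A releasing head leaves an idle cell behind. Any other head leaves $\triangleright$ when moving right and $\triangleleft$ when moving left. On arrival at position $0$ or $2L-1$, the value of $t$ increases by $1$. The one exception is that a releasing head arriving at position $0$ disappears and leaves that cell idle.

**Rule 1 (Abort).** If $y$ is a head $H(0,\mu)$ at position $2L-1$ with $\mu\le5$, change it to $H(L+2,\mu)$.

**Rules 2 and 3 (Work on $x$, respectively $y$).** If the job has a write left, perform the next write on the data of this cell and advance the counter. Otherwise set the job to $\varnothing$.

**Rules 4 and 5 (Fork on $x$, respectively $y$).** Replace a fresh job $\langle*\rangle$ by $\varnothing$. Replace a fresh job $\langle i,u,v\rangle$ by the fresh job $\langle i,v,u\rangle$, with coefficient $-1$ if $u\ne v$ and $0$ if $u=v$.

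The rules never change addresses or colours. Apart from Abort, the changes of status are
$$H\triangleleft\to\triangleright H,\qquad \triangleright H\to H\triangleleft,\qquad \triangleright H\to H\,\text{idle},\qquad \triangleright H\to\text{idle idle}.$$
Inspecting these cases and Abort gives the following fact.

**(I)** If $xy$ is legal, so is $x'y'$. The cells $x$ and $x'$ have the same legal left neighbours, and are both or neither linked left. The same holds for $y$ and $y'$ on the right.

### 2.6. Choosing the machine

Let $x,y\in C_k$ have colours $\kappa,\kappa+1$, and let $\beta$ be the concatenation of their codes. Their *input tape* has $i$th symbol $\beta_i+2\theta(\pi,k,\kappa)_i$.

**Lemma 1.** There are a machine $\pi_*$ and a constant $e$ with the following property, for every $k$ and every machine $\pi$ of size at most $k$. Suppose rule $i$ of $\mathcal R(\pi,k)$ sends $(x,y)$ to $(\varepsilon,x',y',\omega)$. Start $\pi_*$ in state $i$ on the input tape. After $n_k^e$ passes the tape no longer changes, and:

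- the parities of its symbols spell the codes of $x'$ and $y'$;
- the second-lowest binary digits of its first $3n_{k-1}$ symbols spell, least significant digit first, an integer encoding $(\varepsilon,\omega)$.

*Proof.* The output fits because $12f_k+5<L_{k-1}^3$.

To evaluate a rule, one computes the parameters successively up to $L_k$, $f_{k+1}$ and $s_{k+1}$, noting whether $k$ is special. One then performs boundedly many arithmetic operations and comparisons on $O(n_k)$-bit fields, and looks up at most one entry of the table of $\pi$ or of a header. The machine $\pi$ is never run. So a single algorithm, independent of $\pi$ and $k$, does this in polynomial time and linear space.

After enlarging the alphabet, a one-tape Turing machine does the same in polynomial time without leaving its input. A machine in our sense simulates it by marking the two ends and the scanned cell, and making at least one simulated step in every two passes. After the simulation halts, it changes nothing. ∎

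Choose $k_0$, at least the size of $\pi_*$, so that $n_{k+1}^e\le L_k-1$ for all $k\ge k_0$. For $k\ge k_0$, let **$A_k$ be the ring with generators $\Sigma_k$ and relations $\mathcal R(\pi_*,k)$.** It is binomial and graded by word length. Illegal words are zero in it.

## 3. Each level simulates the next

**Lemma 2.**

(a) If Work or Fork changes the job and data of a private cell from $(\nu,z)$ to $(\nu',z')$ with coefficient $\varepsilon$, then $\chi(\nu z)=\varepsilon\chi(\nu'z')$.

(b) Suppose a legal word of length at least $2$ has a private cell carrying $(\nu,z)$. In $A_k$ it equals $\chi(\nu z)$ times the word in which this cell carries $(\varnothing,z^\circ)$.

*Proof.* Part (a) is immediate from the definitions.

For (b), Work replaces $(\nu,z)$ by $(\varnothing,\nu z)$, so assume that $\nu=\varnothing$. Let the active rows $i,i+1$ of $z$ be $u,v$. Using Work, Fork and Work, with fresh jobs, we get
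$$(\varnothing,z)=(\langle i,u,v\rangle,z)=\varepsilon(\langle i,v,u\rangle,z)=\varepsilon(\varnothing,z').$$
Here $z'$ is $z$ with the two rows exchanged, and $\varepsilon$ is $-1$ if $u\neq v$ and $0$ if $u=v$. So we can sort the active rows at the cost of the factor $\chi(z)$. In the same way $\langle*\rangle$ clears the other bits. ∎

A *block* is a legal word with offsets $0,\dots,L-1$. A *unit* is a legal word consisting of one or two blocks, of one of these forms:

- one idle block;
- $\triangleright^{\rho}H\triangleleft^{2L-1-\rho}$, with a non-releasing head at position $\rho$;
- $\triangleright^{\rho}H$, with a releasing head at position $\rho$, followed by idle cells to the end of the block containing $H$.

A *cut* in a legal word is a place between two unlinked neighbours with offsets $L-1$ and $0$. A legal word is *complete* if its first cell has offset $0$ and is not linked left, and its last cell has offset $L-1$ and is not linked right.

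**Lemma 3.** A complete word is uniquely a product of units, and the junctions are its cuts. A legal word of length greater than $4L$ is split by its first and last cuts as $uvu'$, where $v$ is complete and $|u|,|u'|\le2L$.

*Proof.* A cell with nonzero offset that is not linked left is idle. So a cell that is not linked right is followed by idle cells to the end of its block.

Now take a cell of offset $0$ that is not linked left. It is idle or has position $0$. Following the links, we see that it begins a unit, unless the word ends first. The last cell of a unit is not linked right, and a unit has no internal cut. This proves the first assertion.

A block whose first cell is linked left begins at position $L$, so its last cell is not linked right. Hence one of any two successive block boundaries is a cut. The second assertion follows. ∎

**Encoding.** For a letter $X=((\kappa,\beta),z)\in\Sigma_{k+1}$, let $\sigma(X)$ be the idle block with parent colour $\kappa$, tape symbols $\beta$, public data $z$, and $(\varnothing,z^\circ)$ in every private cell. Extend $\sigma$ multiplicatively and linearly.

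**Decoding.** Given a unit $u$, apply Step until there is no head, and let $\varepsilon$ be the product of the coefficients. The process is defined even when a coefficient is zero. The parent colours and tape symbols of the resulting idle blocks give a word $\mathbf c'$ of length $1$ or $2$ over $C_{k+1}$. Only the Execute pass can change data, and it makes at most one write $\omega$, on the public data $z_{\rm pub}$. Put
$$\Phi(u)=\varepsilon\prod_{i\ \mathrm{private}}\chi(\nu_iz_i)\cdot[\mathbf c';\omega z_{\rm pub}]. \tag{2}$$
Since rules do not read data, **$\varepsilon$, $\mathbf c'$, $\omega$ and the jobs $\nu_i$ depend only on the control word of $u$.** By Lemma 2(b),
$$u=\sigma(\Phi(u))\quad\text{in }A_k. \tag{3}$$

**Proposition 4.** The map $\sigma$ induces a ring homomorphism $A_{k+1}\to A_k$ that has an additive left inverse.

*Proof.* Let $u$ be any unit with head $H(0,i)$ at position $2L-1$, where $i\le5$. Let $\bar u$ be the result of Abort. By (2), $\Phi(\bar u)=\lambda[xy;z]$, where $\lambda$ is the product over the private cells and the codes of $x,y$ are the parities of the tape symbols.

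Now run Step from $u$. The Load pass produces the level-$(k+1)$ input tape of $x,y$, whatever else the symbols contained. By Lemma 1 and the choice of $k_0$, the Compute passes find the value $(\varepsilon,x',y',\omega)$ of rule $i$ of level $k+1$. The Read pass discards the old value of $\mu$ and replaces it by the integer encoding $(\varepsilon,\omega)$. The last two passes apply the result and release the window. Thus
$$\Phi(\bar u)=\lambda[xy;z],\qquad\Phi(u)=\lambda\varepsilon[x'y';\omega z]. \tag{4}$$

Every $i$, every $z$ and every pair $x,y$ with consecutive colours arises in this way with $\lambda=1$. Since $u=\bar u$ in $A_k$, equations (3) and (4) show that $\sigma$ respects the corresponding relation. If the colours are not consecutive, the relation is $[xy;z]=0$, and $\sigma[xy;z]$ is illegal. So $\sigma$ is a homomorphism.

Extend $\Phi$ to complete words by multiplying over their units, with values in $A_{k+1}$. Put $\Phi=0$ on all other words. We claim that $\Phi(w)=\varepsilon\Phi(w')$ whenever one rule, applied anywhere in $w$, gives $\varepsilon w'$.

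If the pair is illegal, both sides vanish. Otherwise, by (I), $w$ is complete if and only if $w'$ is, so assume both are. For Step the claim holds by the definition of $\Phi$. This includes the step at which a releasing head splits a two-block unit into two units. For Work and Fork it follows from Lemma 2(a), since Step neither reads nor changes jobs or private data. For Abort it follows from (4) and the relations of $A_{k+1}$.

So $\Phi$ induces an additive map $A_k\to A_{k+1}$. For a word $w$ with consecutive colours, $\Phi(\sigma w)=w$ by (2). For any other word both sides are zero. ∎

**Corollary 5.** For every field $K$, the algebra $A_k^K$ is infinite-dimensional. In the dense variant it has exponential growth.

*Proof.* The maps $\sigma$ remain injective after tensoring with $K$. The degree-one part of $A_j^K$ has dimension $|\Sigma_j|\ge2^{f_j}$, and it embeds in the part of $A_k^K$ of degree $N=L_k\cdots L_{j-1}$. In the dense variant $f_j\ge f_kN/2$, since $\prod_i(1-1/L_i)\ge1/2$. ∎

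## 4. Nilpotence

In this section $K$ is any commutative unital ring. Let $U_k$ be the free $K$-module on $\{0,1\}^{f_k}$, so that $U_{k+1}=U_k^{\otimes\ell_k}$. A tensor product of submodules means its image in the ambient tensor product. Writes, jobs, $\chi$ and $[\mathbf c;\,\cdot\,]$ extend linearly. For a fixed control word, (2) and (3) extend multilinearly.

For a submodule $W\subseteq U_k$, let $W^+$ be the sum of its images under all writes, so that $W\subseteq W^+$. Let $T_k(W)$ be the subalgebra of $A_k^K$ generated by the elements $[x;w]$ with $x\in C_k$ and $w\in W$.

For $W\subseteq U_{k+1}$ and a legal control word $\mathbf c$, say that $[\mathbf c;z]$ has *type $W$* if $z$ is a tensor product with one factor from $W$ for the public cells of each full block, and one factor from $U_k$ for each remaining cell.

**Lemma 6.** If $T_{k+1}(W^+)$ is nilpotent, then all sufficiently long elements of type $W$ vanish in $A_k^K$.

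*Proof.* Factor the element as in Lemma 3. By (2) and (3), each unit factor lies in $\sigma(T_{k+1}(W^+))$. An element of length $N$ has at least $(N-4L_k)/(2L_k)$ consecutive unit factors. ∎

**Lemma 7.** Let $j\ge k_0$. If $W\subseteq U_j$ is spanned by at most $2^{f_j/2}$ elements, then $T_j(W^+)$ is nilpotent.

*Proof.* Put $b=f_j$, $m=2^b$ and $k=j+b/16$. Define submodules of $U_j$ by $Y_j=W^+$ and $Y_{i+1}=Y_i^+$, and put
$$W_i=Y_i^{\otimes f_i/b}\subseteq U_i\qquad(j\le i\le k).$$
A write acts on one tensor factor, so $(W_i^{\otimes\ell_i})^+\subseteq W_{i+1}$. Every legal product of generators of $T_i(W_i)$ has type $W_i^{\otimes\ell_i}$. By Lemma 6, nilpotence of $T_{i+1}(W_{i+1})$ implies that of $T_i(W_i)$. It therefore suffices to treat $T_k(W_k)$.

The module $Y_k$ is spanned by the images of the generators of $W$ under compositions of at most $q=b/16+1$ writes. The number of such maps is at most
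$$\sum_{i\le q}\binom bi2^i\le16^q\sum_{i}\binom bi8^{-i}=16^q(9/8)^b\le2^{4+0.42b}.$$
So $Y_k$ is spanned by at most $2^{4+0.92b}<m-2$ elements.

The level $k$ is special, with rows of length $b$. The functional $\chi$ is alternating and multilinear in the $m$ active rows. A job $\nu$ acts row by row and changes at most two active rows. Hence, when $\nu$ is applied to a pure tensor of elements of $Y_k$, at least $m-2$ active rows still lie in $Y_k$. It follows that $\chi(\nu z)=0$ for all $z\in W_k$.

Every unit contains a private cell. By (2), (3) and Lemma 3, every product of more than $4L_k$ generators of $T_k(W_k)$ is zero. ∎

Call a matrix *linear* if its entries are homogeneous of degree one. Let $\mathcal N_k(d,r)$ be the statement that any $r$ linear $d\times d$ matrices over $A_k^K$ generate a nilpotent algebra.

**Lemma 8.** If $d^2(r|C_k|)^{\ell_k}\le2^{f_{k+1}/2}$, then $\mathcal N_k(d,r)$ holds.

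*Proof.* Write the matrices as $M_i=\sum_{x\in C_k}[x;M_{i,x}]$, where $M_{i,x}$ has entries in $U_k$. Multiply these matrices over the tensor algebra of $U_k$. Let $W\subseteq U_{k+1}$ be spanned by the entries of all the products $M_{i_1,x_1}\cdots M_{i_\ell,x_\ell}$, with $\ell=\ell_k$. By the hypothesis and Lemma 7, $T_{k+1}(W^+)$ is nilpotent.

Expand an entry of $M_{i_1}\cdots M_{i_N}$ over control words. For each legal control word, expand the matrix product at every place except those between two public cells of the same full block. This gives a sum of elements of type $W$. Apply Lemma 6. ∎

**Lemma 9.** Put $r'=r^{L_k}$ and $d'=d(1+r'|\Sigma_{k+1}|)$. Then $\mathcal N_{k+1}(d',r')$ implies $\mathcal N_k(d,r)$.

*Proof.* Put $L=L_k$. Write $M_i=\sum_{X\in\Sigma_k}M_i[X]\,X$, with $M_i[X]\in M_d(K)$. For $I=(i_1,\dots,i_N)$ and $w=X_1\cdots X_N$, put $M_I[w]=M_{i_1}[X_1]\cdots M_{i_N}[X_N]$.

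For $J,J'\in\{1,\dots,r\}^L$, define matrices over $A_{k+1}^K$ by
$$P_J=\sum_{u\text{ one-block unit}}M_J[u]\,\Phi(u),\qquad P_{JJ'}=\sum_{u\text{ two-block unit}}M_{JJ'}[u]\,\Phi(u).$$
The first is linear. The second can be written as $\sum_{X\in\Sigma_{k+1}}X\,P_{J,X,J'}$, with each $P_{J,X,J'}$ linear.

Define $r'$ linear matrices $Q_J$ of size $d'$. Their $d\times d$ blocks are indexed by $0$ and by the pairs $(J',X)$. The nonzero blocks are
$$(Q_J)_{0,0}=P_J,\qquad(Q_J)_{0,(J,X)}=X\cdot 1_d,\qquad(Q_J)_{(J',X),0}=P_{J',X,J}.$$
Then $(Q_{J_1}\cdots Q_{J_q})_{0,0}$ is a sum over all divisions of $1,\dots,q$ into intervals of length $1$ or $2$. Each summand is the corresponding product of matrices $P_{J_i}$ and $P_{J_iJ_{i+1}}$.

Let $N>4L$. In the expansion $M_{i_1}\cdots M_{i_N}=\sum_wM_I[w]\,w$, group the legal words $w=uvu'$ according to the pair $(u,u')$ of Lemma 3. Within a group we may sum over *all* sequences of units of total length $|v|$. Indeed, each legal word of the group then occurs exactly once, and the added words are illegal.

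Write $I=I_0J_1\cdots J_qI_1$, where $|I_0|=|u|$ and $|I_1|=|u'|$. By (3), the sum over the group is
$$M_{I_0}[u]\,u\cdot\sigma\big((Q_{J_1}\cdots Q_{J_q})_{0,0}\big)\cdot M_{I_1}[u']\,u'.$$
Since $q\ge N/L-4$, this vanishes for all large $N$, uniformly in $I$. ∎

**Proposition 10.** In the sparse variant, $\mathcal N_k(d,1)$ holds for all $d$. In the dense variant, $\mathcal N_k(d,r)$ holds for all $d$ whenever $\log r\le f_k/8$.

*Proof.* Starting from $(d_k,r_k)=(d,r)$, define $(d_j,r_j)$ by the recursion of Lemma 9. In the sparse case $r_j=1$. In the dense case
$$\frac{\log r_j}{f_j}=\frac{\log r}{f_k}\prod_{k\le i<j}\frac{L_i}{L_i-1}\le\frac14 .$$
In both cases (1) gives $\log d_{j+1}\le\log d_j+2f_{j+1}$, and hence $\log d_j\le\log d+4f_j$. Therefore
$$\log\big(d_j^2(r_j|C_j|)^{\ell_j}\big)\le2\log d+8f_j+0.26f_{j+1}.$$
Since $f_{j+1}\ge Bf_j$, this is at most $f_{j+1}/2$ for large $j$. Apply Lemma 8 at level $j$, and then Lemma 9 repeatedly. ∎

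To pass to arbitrary matrices we use the standard linearization trick. Given $a_1,\dots,a_r\in M_d(A_k^K)$, choose expressions $a_i=\sum_{1\le|w|\le D}a_i[w]\,w$. Define linear matrices $M_0,\dots,M_r$, with $d\times d$ blocks indexed by the words of length less than $D$, including the empty word $\emptyset$. Their nonzero blocks are
$$(M_0)_{v,vX}=X\cdot1_d,\qquad(M_i)_{v,\emptyset}=\sum_Xa_i[vX]\,X\quad(i\ge1).$$
Writing $a^{(g)}$ for the component of degree $g$, we have
$$\big(M_0^{g_1-1}M_{i_1}\cdots M_0^{g_q-1}M_{i_q}\big)_{\emptyset,\emptyset}=a_{i_1}^{(g_1)}\cdots a_{i_q}^{(g_q)}. \tag{5}$$

**Proof of Theorem B.** Take $A=A_k$ in the dense variant, with $f_k\ge8\log(r+1)$. By Proposition 10, the matrices $M_0,\dots,M_r$ generate a nilpotent algebra. By (5), so do $a_1,\dots,a_r$. Corollary 5 gives the growth. ∎

## 5. Growth and squares

**Proof of Theorem A.** Take $A=A_{k_0}$ in the sparse variant. Corollary 5 shows that $A^K$ is infinite-dimensional.

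*Nil property.* Let $a\in M_d(A^K)$, and form $M_0,M_1$ as above. Proposition 10, applied over the polynomial ring $K[\tau]$, gives an $N_0$ such that $(M_0+\tau M_1)^N=0$ for all $N\ge N_0$.

The block column $\emptyset$ of $M_0$ is zero. So by (5), the coefficient of $\tau^q$ in the $(\emptyset,\emptyset)$ block of this power is $(a^q)^{(N)}$. All components of $a^{N_0}$ have degree at least $N_0$. Hence $a^{N_0}=0$.

*Growth.* Let $E_k$ consist of the empty word, the single letters, and the legal words of length between $2$ and $4L_k$ whose private cells all carry $(\varnothing,z^\circ)$. By Lemma 2(b), every word of length at most $4L_k$ equals an integer multiple of a word in $E_k$.

A legal word in $E_k$ meets at most five blocks, each containing at most one head. It is determined by:

- its length and first address;
- the pattern of statuses in each block, including the positions and the head;
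- at most $5s_{k+1}=100Bn_k$ symbols from the fixed alphabet of $\pi_*$;
- at most $5Bf_k=5B^2n_k$ bits of public data.

So $|E_k|\le2^{cn_k}$, for a constant $c$ independent of $k$.

Let $g_k(N)$ be the least number of words that span the part of $\mathbb Z\oplus A_k$ of degree at most $N$. Lemma 3 and (3) give
$$g_k(N)\le|E_k|^2\,g_{k+1}(N/L_k),$$
and $g_k(N)\le|E_k|$ when $N\le4L_k$.

For large $N$, let $j$ be least with $L_j\ge N$. Then $n_j=Bn_{j-1}\le B\log N$, and so
$$g_{k_0}(N)\le\prod_{k=k_0}^j|E_k|^2\le2^{4cn_j}\le N^{4cB}.$$
Thus $A^K$ has GK dimension at most $4cB$. ∎

**Proof of Theorem E.** Let $S$ be the semigroup with zero given by the sparse presentation of $A_{k_0}$ with all signs removed. It is also finitely presented as an ordinary semigroup, by adding a generator for the zero. Its contracted semigroup algebra over $\mathbb F_2$ is $A_{k_0}^{\mathbb F_2}$. So $S$ is infinite and has polynomial growth. The identity $x^2=0$ follows from this claim.

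*Claim.* Let $k\ge k_0$, and let $w$ be a word whose control word has a period $P$, with $|w|>P$ and $|w|\ge2P-5$. Then $w=0$ in $A_k$.

Take a counterexample with $P$ least, over all $k$, and put $L=L_k$. The word $w$ is legal, so its addresses force $8L\mid P$. Write $w=uvu'$ as in Lemma 3. Decoding the units gives $v=\lambda\sigma(w')$, for an integer $\lambda$ and a word $w'$ that is nonzero in $A_{k+1}$. With $P'=P/L\ge8$, we have
$$|w'|\ge(2P-5-4L)/L\ge2P'-5>P'.$$

Two blocks of $v$ at distance $P$ have the same control word. The links at the ends of a block show whether it is a whole unit, the first half of one, or the second half of one. So the units containing these two blocks are translates of each other by $P$, and have the same control word.

By (2), they decode to the same control word. Hence the control word of $w'$ has period $P'<P$, a contradiction. ∎

## 6. Groups and Lie algebras

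For a unital ring $R$, let $\mathrm{St}_5(R)$ be the Steinberg group, and let $K_2(5,R)$ be the kernel of $\mathrm{St}_5(R)\to\mathrm{GL}_5(R)$. We use four published results, all valid for noncommutative rings.

1. If $R$ is a finitely presented ring, then $\mathrm{St}_5(R)$ is finitely presented [KM, Theorem 3].
2. If $R$ is finitely generated, then $\mathrm{St}_5(R)$ has property (T) [EJ].
3. If $R$ has stable rank one, for example if $R$ is local, then $K_2(5,R)$ injects into the abelian group $K_2(R)$ [vdK].
4. If $R$ is an $\mathbb F_p$-algebra, then $K_2(R)\to K_2(R[\tau])$ becomes an isomorphism after inverting $p$ ([We]; see also [Ta, Theorem 1.2(ii)]).

**Proof of Theorem C.** Take $A$ from Theorem B, and put $J=A^{\mathbb F_p}$ and $R=\mathbb F_p\oplus J$. The ring $R$ is finitely presented. It is local because $J$ is nil.

The grading gives a homomorphism $R\to R[\tau]$ that multiplies degree $n$ by $\tau^n$. Following it by evaluation at $1$ gives the identity. Following it by evaluation at $0$ gives a map that factors through $\mathbb F_p$. By result 4, the two evaluations agree on $K_2$ after inverting $p$. Since $K_2(\mathbb F_p)=0$, every element of $K_2(R)$ has $p$-power order. By result 3, $Z=K_2(5,R)$ is an abelian $p$-group.

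Let $G$ be the kernel of $\mathrm{St}_5(R)\to\mathrm{GL}_5(\mathbb F_p)$. It has finite index, so it is finitely presented and has property (T). It is infinite, because its image in $\mathrm{GL}_5(R)$ contains $1+JE_{12}$.

Let $H\le G$ be generated by $r$ elements, with images $1+a_i$, where $a_i\in M_5(J)$. The algebra $N$ generated by the $a_i$ is nilpotent, and hence finite. So $H/(H\cap Z)$ embeds in the finite $p$-group $1+N$. Then $H\cap Z$ is a finitely generated abelian $p$-group, and so is finite. Thus $H$ is a finite $p$-group.

For $r\ge2$, the group $G$ is therefore an Engel group. It is not nilpotent, since finitely generated nilpotent torsion groups are finite. ∎

**Proof of Theorem D.** We use a Lie version of the argument of [KM]. Let $J=A^K$ be as in Theorem A or B. Let $\mathfrak h\subseteq M_5(J)$ be the graded Lie algebra generated by the elements $XE_{ij}$, where $X$ is a letter and $i\ne j$. It contains $JE_{12}$, so it is infinite-dimensional.

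Let $\mathfrak g$ have the same generators, subject to the relations of $\mathfrak h$ of degree at most $3$. It is finitely presented. We show that the kernel of $\mathfrak g\to\mathfrak h$ is central.

*Step 1.* There are lifts $x_{ij}(w)\in\mathfrak g$ of $wE_{ij}$, for all words $w$, such that
$$[x_{ik}(u),x_{kj}(v)]=x_{ij}(uv)\ \ (i\ne j),\qquad[x_{ij}(u),x_{kl}(v)]=0\ \ (j\ne k,\ i\ne l). \tag{6}$$
In total degree at most $3$ this holds by definition. Suppose it holds in degrees less than $N$, where $N\ge4$.

For $|w|=N$, $k\notin\{i,j\}$ and $w=uv$ with $0<|u|=s<N$, put $y(k,s)=[x_{ik}(u),x_{kj}(v)]$. Let $k\ne l$ and $s<s'$, and cut $w=u_1u_2u_3$ at $s$ and $s'$. Since $x_{ik}(u_1)$ and $x_{lj}(u_3)$ commute, the Jacobi identity gives
$$y(k,s)=[x_{ik}(u_1),[x_{kl}(u_2),x_{lj}(u_3)]]=y(l,s').$$
There are three values of $k$ and at least three values of $s$, so all the $y(k,s)$ coincide. Call their common value $x_{ij}(w)$.

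For the second relation in (6) we may assume that $u=u_1u_2$, with both factors nonempty. Choose $m\notin\{i,j,k,l\}$. Then $x_{ij}(u)=[x_{im}(u_1),x_{mj}(u_2)]$, and both entries commute with $x_{kl}(v)$ by induction.

Extend the $x_{ij}$ linearly. By (6), their common kernel is an ideal, and it contains the quadratic defining relations. So they induce maps $J\to\mathfrak g$. These are injective, as one sees in $\mathfrak h$.

*Step 2.* Let $\mathfrak d$ be spanned by the elements $\delta=[x_{ij}(u),x_{ji}(v)]$. We claim that $[\delta,x_{kl}(w)]\in x_{kl}(J)$.

If $\{k,l\}\ne\{i,j\}$, this follows from (6) and the Jacobi identity. Suppose that $\{k,l\}=\{i,j\}$ and that one of $u,v,w$ has length at least $2$. Expand the corresponding element through a third index by (6). The Jacobi identity then reduces the claim to the first case. In the remaining case the total degree is $3$, and the claim holds because it holds in $\mathfrak h$.

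It follows that $\mathfrak g=\mathfrak d+\sum x_{ij}(J)$. An element of the kernel must lie in $\mathfrak d$, since $\mathfrak d$ maps to diagonal matrices. Its bracket with $x_{kl}(w)$ lies both in $x_{kl}(J)$ and in the kernel, so it is zero. Thus the kernel is central.

If $A$ comes from Theorem B, the $r$-generated subalgebras of $\mathfrak h$ are nilpotent, and hence so are those of $\mathfrak g$. If $A$ comes from Theorem A, all elements of $\mathfrak h$ are ad-nilpotent, and hence so are those of $\mathfrak g$. In that case the decomposition $\mathfrak g=\mathfrak d+\sum x_{ij}(J)$ also gives polynomial growth. ∎

## References

[BSS] J. Bell, L. Small, A. Smoktunowicz, *Primitive algebraic algebras of polynomially bounded growth*, arXiv:1011.4133.

[BY] J. Bell, A. Young, *On the Kurosh problem for algebras over a general field*, arXiv:1102.0362.

[DRS] B. Durand, A. Romashchenko, A. Shen, *Fixed-point tile sets and their applications*, J. Comput. System Sci. 78 (2012).

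[EJ] M. Ershov, A. Jaikin-Zapirain, *Property (T) for noncommutative universal lattices*, Invent. Math. 179 (2010).

[Ga] P. Gács, *Reliable cellular automata with self-organization*, J. Stat. Phys. 103 (2001).

[Go] E. S. Golod, *On nil-algebras and finitely approximable $p$-groups*, Izv. Akad. Nauk SSSR Ser. Mat. 28 (1964); *Some problems of Burnside type*, Proc. ICM (Moscow, 1966).

[IK] I. Ivanov-Pogodaev, A. Kanel-Belov, *The complexes with property of uniform ellipticity*, arXiv:1912.01687; *Deterministic coloring of a family of complexes*, arXiv:2007.02862; *Semigroup of paths on a family of complexes with uniform ellipticity*, arXiv:2206.11031.

[IM] I. Ivanov-Pogodaev, S. Malev, *A construction of a finitely presented semigroup containing nonnilpotent nil ideal*, arXiv:1612.03965.

[KM] S. Krstić, J. McCool, *Presenting $\mathrm{GL}_n(k\langle T\rangle)$*, J. Pure Appl. Algebra 141 (1999).

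[LS] T. Lenagan, A. Smoktunowicz, *An infinite dimensional affine nil algebra with finite Gelfand–Kirillov dimension*, J. Amer. Math. Soc. 20 (2007).

[LSY] T. Lenagan, A. Smoktunowicz, A. Young, *Nil algebras with restricted growth*, arXiv:1008.4461.

[OA] OpenAI, *An infinite finitely presented periodic group*, and a companion manuscript on residual finiteness, 2026 (cited from memory).

[OS] A. Ol'shanskii, M. Sapir, *Non-amenable finitely presented torsion-by-cyclic groups*, Publ. Math. IHÉS 96 (2002).

[Ta] G. Tabuada, *$\mathbb A^1$-homotopy invariance of algebraic $K$-theory with coefficients and Kleinian singularities*, arXiv:1502.05364.

[vdK] W. van der Kallen, *Injective stability for $K_2$*, Ann. Sci. École Norm. Sup. (4) 9 (1976).

[We] C. Weibel, *Mayer–Vietoris sequences and module structures on $NK_*$*, Lecture Notes in Math. 854, Springer, 1981.
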